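\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\Sc}{{\mathfrak S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

\title[Hydrodynamic limit for BO]{Hydrodynamic limit and propagation of local Gibbs measures for the Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the generalized hydrodynamics of the periodic Benjamin-Ono equation from its deterministic dynamics. For locally stationary data of finite $L^2$ density, the local density of states of the Lax operator converges, for all times, to a solution of a free transport equation, which determines the limits of $u$ and $u^2$. For gaussian data we obtain the corresponding central limit theorem. We also prove that every solution is macroscopically homogeneous at most times, and that a local Gibbs measure evolves into a local Gibbs measure, up to a density bounded independently of the volume.
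\end{abstract}
\maketitle

\section{Introduction and statement of the results}

\subsection{The hydrodynamic limit}
This article describes the large scale evolution of the Benjamin-Ono equation (BO) away from statistical equilibrium. Tzvetkov and Visciglia \cite{TV} attached a weighted gaussian measure to each higher order conservation law of BO and conjectured its invariance. The conjecture was proved in \cite{TV2,TV3,DTV}, and the Gibbs measure was treated in \cite{D}. These measures are equilibrium states, of the kind now called generalized Gibbs ensembles.

The next question is to predict the motion of a long random wave whose statistics vary slowly in space. For integrable systems the expected answer is a kinetic equation for the local spectral density of the Lax operator. It is known as the soliton gas equation \cite{Z,EK}, or as generalized hydrodynamics \cite{BCDF,CDY,Sp}. We prove that this prediction holds for BO, with no smallness, mixing or equilibrium assumption on the data.

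Consider real solutions of
\begin{equation}\label{bo}
\partial_t u=\e H\partial_x^2u-\partial_x(u^2),\qquad x\in\T=\R/2\pi\Z,\quad 0<\e\leq1,
\end{equation}
where $H$ is the Hilbert transform. The function $u(\e t,\e y)$ solves the equation with $\e=1$ on a circle of length $2\pi/\e$. Hence $\e\to0$ is the large volume limit in the Euler scaling, and $y=x/\e$ is the microscopic variable. (For $\e=1$, the function $-2u(-t,x)$ solves BO as normalized in \cite{TV}.) By \cite{M,GK}, equation \eqref{bo} has a global continuous flow $\Phi_t$ on $L^2(\T)$, which preserves the mean and the $L^2$ norm. We write $u(t)=\Phi_tu_0$.

Let $\Pi$ be the projector of $L^2(\T)$ on the space $L^2_+$ of functions with nonnegative frequencies. Set $T_uh=\Pi(uh)$ and $D=-i\partial_x$. The Lax operator
$$L_u=\e D-T_u$$
on $L^2_+$ has simple eigenvalues $\lambda_0<\lambda_1<\cdots$, with normalized eigenfunctions $\psi_n$. Its \emph{local density of states} is the positive measure $\nu[u]$ on $\T\times\R$ defined by
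$$\nu[u](b)=\e\sum_{n\geq0}\int_\T b(x,\lambda_n)|\psi_n(x)|^2dx ,$$
where $dx$ has total mass one. For $g\in C_c^\infty(\R)$ we put
$$\rho_g[u](x)=\e\sum_{n\geq0}g(\lambda_n)|\psi_n(x)|^2 .$$
This is the spatial density of the conserved quantity $\e\tr g(L_u)$.

We now describe the data. We call \emph{stationary law} a translation invariant probability measure $P$ on real $L^2_{loc}(\R)$ such that $m(P)=\E_P\int_0^1V(y)^2dy<\infty$. A family $(u^\e)$ in $L^2(\T)$ has the \emph{local profile} $(P_x)_{x\in\T}$, a measurable family of stationary laws, if as $\e\to0$
\begin{equation}\label{profile}
\begin{gathered}
\int_\T\chi(x)F\big(u^\e(x+\e\,\cdot)\big)dx\to\int_\T\chi(x)\,\E_{P_x}F\,dx,\\
\int_\T(u^\e)^2dx\to\int_\T m(P_x)dx<\infty,
\end{gathered}
\end{equation}
for all $\chi\in C(\T)$ and all bounded continuous $F$ on $L^2_{loc}(\R)$. The basic example is
\begin{equation}\label{data}
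u_0^\e(x)=a(x)+\sigma(x)V(x/\e),\qquad 0\leq x<2\pi,
\end{equation}
where $a,\sigma$ are bounded and piecewise continuous and $V$ has an ergodic stationary law. By the ergodic theorem, \eqref{profile} holds almost surely, with $P_x$ the law of $a(x)+\sigma(x)V$. One may take for $V$ the gaussian process with spectral density $(1+|\xi|^k)^{-1}$, $k\geq2$, which is a large volume analogue of the measure $\mu_{k/2}$ of \cite{TV}.

Every stationary law $P$ has a density of states $f_P:\R\to[0,1]$. It is the limit of the expected eigenvalue distribution of the Lax operator of a long periodized sample (Proposition~\ref{dos}). Given a local profile, we set
$$f(t,x,\lambda)=f_{P_{x+2\lambda t}}(\lambda),\qquad\text{so that}\qquad\partial_tf-2\lambda\partial_xf=0,$$
and
$$\bar u(t,x)=\int_\R\big(f-\one_{\lambda>0}\big)d\lambda,\qquad \bar e(t,x)=2\int_\R\lambda\big(\one_{\lambda>0}-f\big)d\lambda .$$
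Finally, fix an even $\varphi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For dyadic $K$ let $\pi_K=\varphi(D/K)$, which averages over $(\e K)^{-1}$ microscopic units. Our main result is the following.

\begin{thm}\label{main}
Let $(u_0^\e)$ have the local profile $(P_x)$, let $u^\e(t)=\Phi_tu_0^\e$ and let $T>0$.

{\rm(i)} For $b\in C_c(\T\times\R)$ and $\chi\in C(\T)$ we have, as $\e\to0$ and uniformly in $|t|\leq T$,
$$\nu[u^\e(t)](b)\to\iint bf(t)\,dx\,d\lambda,$$
$$\int\chi u^\e(t)dx\to\int\chi\bar u(t)dx,\qquad \int\chi\,u^\e(t)^2dx\to\int\chi\bar e(t)dx.$$

{\rm(ii)} If $K_\e\to\infty$ and $\e K_\e\to0$, then for every $g\in C_c^\infty(\R)$
$$\pi_{K_\e}u^\e\to\bar u,\qquad \pi_{K_\e}\rho_g[u^\e]\to\int gf\,d\lambda\qquad\text{strongly in }L^1([-T,T]\times\T).$$
\end{thm}

In (ii) the averaging window $(\e K_\e)^{-1}$ may grow arbitrarily slowly. The kinetic equation therefore describes the conserved densities at every scale above the microscopic one.

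\begin{example}
(a) If $u_0^\e=u_0$ is a fixed function, then $f(0,x,\lambda)=\one_{\lambda>-u_0(x)}$. We recover the zero dispersion limit, in which $\bar u$ is the alternating sum of the branches of the multivalued Burgers solution.

(b) Let $P$ be the law of a random translate of an $\ell$-periodic function. Taking $\e=2\pi/(N\ell)$ and using the Floquet decomposition, one sees that $f_P$ is the indicator function of a union of bands. For a modulated periodic wave, each band edge $r$ thus solves $\partial_tr=2r\partial_xr$. These are the Whitham equations of \cite{DK}, and Theorem~\ref{main} continues them past the breaking time.

(c) Take $a=0$ and $\sigma=\one_{[\pi,2\pi)}$ in \eqref{data}, with $V\neq0$ centered and of law $P$. Then $\bar u(0)=0$, but $\bar u(t,ct)\to\int_{-\infty}^{-c/2}f_P\,d\lambda$ as $t\downarrow0$, for every $c>0$. The random wave emits a gas of solitons which raises the mean level in front of it.
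\end{example}

\subsection{Fluctuations and local equilibrium}
For a function $b$ on $\T\times\R$ we write $b^t(x,\lambda)=b(x-2\lambda t,\lambda)$. Let ${\mathcal A}$ be the space of real trigonometric polynomials in $x$ with coefficients in $C_c^\infty(\R)$. It is preserved by $b\mapsto b^t$. The next theorem says that the fluctuations solve the same transport equation, with no additional noise.

\begin{thm}\label{clt}
Let $u_0^\e$ be given by \eqref{data}, where $V$ is a centered stationary gaussian process with continuous integrable covariance. Set
$$Y_t^\e(b)=\e^{-1/2}\big(\nu[u^\e(t)](b)-\E\,\nu[u^\e(t)](b)\big).$$
There is a centered gaussian field $(Y(b))_{b\in{\mathcal A}}$ such that the finite dimensional laws and the covariances of $(Y^\e_t(b))_{t\in\R,\,b\in\mathcal A}$ converge to those of $(Y(b^t))_{t\in\R,\,b\in\mathcal A}$.
\end{thm}

Our third result holds for every solution and on every long time window, however late. It shows that the flow is macroscopically homogeneous at most times, although it is recurrent.

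\begin{thm}\label{hom}
There is an absolute constant $C$ such that for all $0<\e\leq1$, $u_0\in L^2(\T)$, $t_0\in\R$, $T\geq1$ and dyadic $1\leq K\leq1/\e$,
$$\frac1T\int_{t_0}^{t_0+T}\Big\|\pi_Ku(t)-\int u_0\,dx\Big\|_{L^1}dt\leq C(1+\|u_0\|_{L^2})\big(T^{-1/4}+(\e K)^{1/6}\big).$$
\end{thm}

We now return to invariant measures. Let $\mu$ be any Borel probability measure on $L^2(\T)$ which is invariant under $\Phi_t$. For instance, $\mu$ may be the image under $u\mapsto-\e u/2$ of a normalized measure of \cite{TV}. For real $\beta\in C_c^\infty(\T\times\R)$ we define the \emph{local Gibbs measure}
$$d\mu^\beta=Z_\beta^{-1}\exp\Big(-\sum_n\int\beta(x,\lambda_n)|\psi_n(x)|^2dx\Big)d\mu ,$$
where $Z_\beta$ is the normalizing constant. The exponent is extensive, that is, of order $1/\e$. When $\beta$ does not depend on $x$, the measure $\mu^\beta$ is again invariant.

\begin{thm}\label{gibbs}
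Let $\beta_t(x,\lambda)=\beta(x+2\lambda t,\lambda)$. There is a constant $C$, depending on $\beta$ but not on $\e$ or $\mu$, such that for all $t\in\R$
$$e^{-C(1+|t|)}\,\mu^{\beta_t}\leq(\Phi_t)_*\mu^\beta\leq e^{C(1+|t|)}\,\mu^{\beta_t}.$$
\end{thm}

Propagation of local equilibrium usually means that the relative entropy of these two measures is $o(1/\e)$, see \cite{OVY}. Here it is $O(1)$. In particular any law of large numbers valid under $\mu^{\beta_t}$, for conserved observables or not, is valid for the evolved measure.

\subsection{Comparison with earlier work}
Hydrodynamic limits of deterministic integrable systems are known for hard rods \cite{BDS}, for the box-ball system \cite{CS} and, very recently, for the Toda lattice \cite{AN1}. Fluctuations for the Toda lattice are studied in \cite{AN2}. We are not aware of a published derivation for a dispersive PDE with general random data.

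For BO, the zero dispersion limit with a fixed datum, which is example (a), was obtained in \cite{MX,Ga,G2,Ma}; see the survey \cite{GGM}. The spectral shift function of a periodic potential was studied in \cite{Mo}, and deterministic soliton gases on the line were constructed in \cite{PT}. For Calogero particles, the idea of localizing the Lax spectrum by means of the eigenvectors, and the prediction of free streaming, are due to Bulchandani, Kulkarni, Moore and Cao \cite{BKMC}; see also \cite{BE}.

Our starting point is the identity behind G\'erard's explicit formula \cite{G1}, together with the commutation relations of G\'erard and Kappeler \cite{GK}. Random data oscillate on the scale $\e$, so the Lax operator is not semiclassical and its eigenfunctions are not explicit. We replace semiclassical analysis by two bounds which do not depend on the potential at all. The first is a transport estimate with error $O(\e)$ (Proposition~\ref{transport}). The second is an exclusion principle in phase space (Lemma~\ref{excl}). Together they give an averaging lemma in the spirit of \cite{GLPS}, valid down to the microscopic scale.

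We do not prove that, for general data, the observables which are not conserved relax to their values in a generalized Gibbs ensemble. Theorem~\ref{main} does not need this property.

\begin{notation}
We write $\|\cdot\|$ for the norm of $L^2(\T)$ and for operator norms, and $\|\cdot\|_{\Sc_1}$, $\|\cdot\|_{\Sc_2}$ for the trace and Hilbert-Schmidt norms. The operator $S$ is multiplication by $e^{ix}$ on $L^2_+$, and $H^1_+=H^1\cap L^2_+$. We set
$$R_u(z)=(L_u-z)^{-1},\qquad \omega(z)=|\im z|^{-1}+|\im z|^{-2},\qquad |g|_*=\sum_{j=0}^2\|g^{(j)}\|_{L^1(\R)}.$$
The truncation at height $M$ is $\Theta_Mv=\max(-M,\min(v,M))$. Constants do not depend on $\e$ or on the potential unless this is stated.
\end{notation}

Sections \ref{secLax}--\ref{secDos} contain the estimates, and Sections \ref{secMain}--\ref{secLast} the proofs of the theorems.

\section{On the structure of the Lax operator}\label{secLax}

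We recall the following facts from \cite[Sections 2 and 3]{GK}. They are stated there for $\e=1$, and we use that $L_u$ is $\e$ times the Lax operator of $u/\e$. For real $u\in L^2(\T)$, the operator $L_u$ is selfadjoint on $H^1_+$, is bounded below and has compact resolvent. Moreover
\begin{gather}
\gamma_n:=\lambda_n-\lambda_{n-1}-\e\geq0,\qquad n\geq1,\label{gap}\\
S^*L_uh=(L_u+\e)S^*h-\langle h|1\rangle S^*\Pi u,\qquad h\in H^1_+,\label{comm}\\
\int u\,dx=-\lambda_0-\sum_{n\geq1}\gamma_n,\qquad \|u\|^2=\Big(\int u\,dx\Big)^2+2\e\sum_{n\geq1}n\gamma_n.\notag
\end{gather}
Let ${\mathcal N}_u$ be the indicator function of $\bigcup_n[\lambda_n,\lambda_n+\e)$. Integrating $2\lambda$ over the gaps, we can rewrite the last line as
\begin{equation}\label{trace}
\|u\|^2=2\int_\R\lambda\big(\one_{\lambda>0}-{\mathcal N}_u\big)d\lambda .
\end{equation}
The integrand is nonnegative. From \eqref{gap} we get
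\begin{equation}\label{count}
\Big|\e\sum_ng(\lambda_n)-\int g\,{\mathcal N}_u\,d\lambda\Big|\leq\e\|g'\|_{L^1},\qquad \nu[u](1\otimes|g|)\leq|g|_* .
\end{equation}
By \eqref{gap} again, and by computing in the Fourier basis,
\begin{equation}\label{HS}
\e\|R_u(z)\|_{\Sc_2}^2\leq C\omega(z),\qquad \e\|T_hR_0(z)\|_{\Sc_2}^2\leq C\omega(z)\|h\|^2 .
\end{equation}
In particular, for fixed $\e$, the map $u\mapsto L_u$ is continuous on $L^2$ in the norm resolvent sense.

We shall use the Helffer-Sj\"ostrand formula \cite[Chapter 2]{Da}. If $\tilde g$ is a compactly supported $C^1$ extension of $g\in C_c^\infty(\R)$ to $\C$ with $|\bar\partial\tilde g|\leq C|\im z|$, then
\begin{equation}\label{hs}
g(L_u)=\frac1\pi\int_\C\bar\partial\tilde g(z)R_u(z)\,d^2z .
\end{equation}
Except in Section \ref{secTr}, we choose $\tilde g$ such that $|\bar\partial\tilde g|\leq C_N|\im z|^N$ for all $N$.

The dynamics enters through the next lemma, which is due to G\'erard.

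\begin{lem}\label{W}
For $u_0\in L^2(\T)$ and $t\in\R$ there is a unitary operator $W$ on $L^2_+$ such that
$$W^*L_{u(t)}W=L_{u_0},\qquad W^*\Pi u(t)=\Pi u_0,\qquad W^*S^*W=A_t:=e^{it(2L_{u_0}+\e)}S^*.$$
\end{lem}

\pf Let first $\e=1$ and let $u_0$ be smooth. In \cite[Section 2]{G1} one finds a unitary $U$ with
$$U^*L_{u(t)}U=L_{u_0},\qquad U^*1=e^{itL_{u_0}^2}1,\qquad U^*S^*U=e^{it(L_{u_0}+1)^2}S^*e^{-itL_{u_0}^2}.$$
Since $\Pi u=-L_u1$, we can take $W=Ue^{itL_{u_0}^2}$. The case of a general $\e$ follows because $\e^{-1}u(t/\e)$ solves \eqref{bo} with $\e=1$.

If $u_0\in L^2$, we approximate it by smooth data. The corresponding unitaries map eigenlines to eigenlines, and these lines converge. By diagonal extraction a subsequence converges strongly to a unitary $W$, which satisfies the three identities.\fin

\section{A transport estimate}\label{secTr}

The following proposition is the basis of all our results.

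\begin{prop}\label{transport}
Let $\chi$ be a trigonometric polynomial of degree at most $K$, with $K\geq1$. Let $g\in C_c^\infty(\R)$ and $b=\chi\otimes g$. For all $u_0\in L^2(\T)$ and $t\in\R$,
$$\big|\nu[u(t)](b)-\nu[u_0](b^t)\big|\leq C\e K(1+K|t|)\,\|\chi\|_{L^\infty}|g|_* .$$
\end{prop}

By expanding in Fourier series in $x$, we deduce that for every $b\in C_c^\infty(\T\times\R)$
\begin{equation}\label{egorov}
\big|\nu[u(t)](b)-\nu[u_0](b^t)\big|\leq C_b\,\e(1+|t|).
\end{equation}
The proof of the proposition needs two lemmas.

\begin{lem}\label{commut}
We have $\|[R_u(z),S^*]\|_{\Sc_1}\leq C|\im z|^{-1}$.
\end{lem}

\pf By \eqref{comm}, the operator $R_u(z-\e)S^*-S^*R_u(z)$ has rank at most one. Its trace norm thus equals its operator norm, which is at most $2|\im z|^{-1}$. By \eqref{gap},
$$\|R_u(z-\e)-R_u(z)\|_{\Sc_1}\leq\sum_n\int_{\lambda_n}^{\lambda_n+\e}\frac{d\lambda}{|\lambda-z|^2}\leq\frac\pi{|\im z|}.$$\fin

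\begin{lem}\label{row}
Let $\chi=\sum_{|k|\leq K}c_ke^{-ikx}$ and $p_j(\zeta)=\sum_{k=j}^Kc_k\zeta^{k-j}$. If $A$ is a contraction and $B$ is trace class, then
$$\sum_{j=1}^K\big|\tr\big(S^{*(j-1)}Bp_j(A)\big)\big|\leq CK\|\chi\|_{L^\infty}\|B\|_{\Sc_1}.$$
\end{lem}

\pf Put $q(\zeta)=\sum_kc_k\zeta^k$. For $|w|=|\zeta|=1$, the quotient $(q(w)-q(\zeta))/(w-\zeta)$ equals $\sum_{j\geq1}p_j(\zeta)w^{j-1}$ plus negative powers of $w$. By Bernstein's inequality it is bounded by $C\|\chi\|_{L^\infty}\min(K,|w-\zeta|^{-1})$. Parseval's identity in $w$ gives $\sum_j|p_j(\zeta)|^2\leq CK\|\chi\|_{L^\infty}^2$. Using a unitary dilation of $A$, we deduce
$$\sum_j\|p_j(A)^*h\|^2\leq CK\|\chi\|_{L^\infty}^2\|h\|^2 .$$
If $B=\langle\cdot|h\rangle h'$, the $j$-th trace equals $\langle S^{*(j-1)}h'|p_j(A)^*h\rangle$, and we conclude by the Cauchy-Schwarz inequality in $j$. The general case follows from the singular value decomposition of $B$.\fin

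\noindent{\bf Proof of Proposition \ref{transport}.}
We may assume that $g$ and $\chi=\sum c_ke^{-ikx}$ are real. The mode $k=0$ is conserved, and the modes $k<0$ are the conjugates of the modes $k>0$. Write $L=L_{u_0}$ and $A=A_t$. By Lemma \ref{W}, for $k\geq1$,
$$\nu[u(t)](e^{-ikx}\otimes g)=\e\tr\big(g(L_{u(t)})S^{*k}\big)=\e\tr\big(g(L)A^k\big).$$
Let $g_j(\lambda)=g(\lambda)e^{ijt(2\lambda+\e)}$. Then $g_{j-1}(L)A=S^*g_j(L)+[g_j(L),S^*]$, and by induction
$$g(L)A^k=S^{*k}g_k(L)+\sum_{j=1}^kS^{*(j-1)}[g_j(L),S^*]A^{k-j}.$$
Multiply by $\e c_k$, take the trace and sum over $k$. We obtain
\begin{equation}\label{exact}
\nu[u(t)](b)=\nu[u_0]\big(\chi(x-(2\lambda+\e)t)g(\lambda)\big)+2\e\operatorname{Re}{\mathcal E},
\end{equation}
where
$${\mathcal E}=\sum_{j=1}^K\tr\big(S^{*(j-1)}[g_j(L),S^*]p_j(A)\big).$$
By Bernstein's inequality and \eqref{count}, the first term in \eqref{exact} differs from $\nu[u_0](b^t)$ by at most $\e K|t|\,\|\chi\|_{L^\infty}|g|_*$.

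To estimate $\mathcal E$, put $\Lambda=1+K|t|$ and use in \eqref{hs} the extensions
$$\tilde g_j(\lambda+i\eta)=\big(g_j(\lambda)+i\eta g_j'(\lambda)\big)\varphi(\Lambda\eta).$$
For all $j\leq K$ they satisfy
$$|\bar\partial\tilde g_j(\lambda+i\eta)|\leq w(\lambda+i\eta):=C\Lambda^2|\eta|\,\one_{|\eta|\leq2/\Lambda}\,(|g|+|g'|+|g''|)(\lambda).$$
Lemmas \ref{row} and \ref{commut} now give
$$|{\mathcal E}|\leq CK\|\chi\|_{L^\infty}\int_\C\frac{w(z)}{|\im z|}d^2z\leq CK\Lambda\|\chi\|_{L^\infty}|g|_* .$$\fin

\section{An averaging estimate}

Let $\Delta_K=\pi_K-\pi_{K/2}=\varphi_0(D/K)$. The function $\varphi_0$ is supported in $\frac12\leq|\xi|\leq2$, and $\pi_{1/2}$ is the projector on constants. In this section we prove the following bound.

\begin{prop}\label{aver}
For all $u_0\in L^2(\T)$, $g\in C_c^\infty(\R)$, $t_0\in\R$, $T>0$ and dyadic $1\leq K\leq1/\e$,
$$\frac1T\int_{t_0}^{t_0+T}\|\Delta_K\rho_g[u(t)]\|_{L^1}dt\leq C|g|_*\big((KT)^{-1/2}+(\e K)^{1/3}\big).$$
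\end{prop}

We first localize \eqref{gap} in space. The idea is to replace the shift, which is used in \cite{GK} to prove \eqref{gap}, by a Blaschke factor.

\begin{lem}\label{excl}
If $I\subset\T$ is an arc and $J\subset\R$ is an interval, with lengths such that $|I||J|\geq\e$, then $\nu[u](I\times J)\leq C|I||J|$ for every $u\in L^2(\T)$.
\end{lem}

\pf Let $q$ have modulus $1-|I|/(4\pi)$ and argument equal to the center of $I$. Set
$$B(x)=\frac{e^{ix}-q}{1-\bar qe^{ix}},\qquad p(x)=\frac{1-|q|^2}{|e^{ix}-q|^2}.$$
Then $DB=pB$, $p\leq C/|I|$ on $\T$, and $p\geq c/|I|$ on $I$. Multiplication by $B$ is an isometry of $L^2_+$ whose range has codimension one, and
$$\langle L_u(Bh)|Bh\rangle=\langle(L_u+\e T_p)h|h\rangle .$$
Let $\lambda_n^s$ and $\psi_n^s$ be the eigenvalues and eigenfunctions of $L_u+s\e T_p=L_{u-s\e p}$. The min-max principle gives $\lambda_n^0\leq\lambda_n^1\leq\lambda_{n+1}^0$. The eigenvalues are simple, so $\partial_s\lambda_n^s=\e\int p|\psi_n^s|^2dx$.

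Let $z$ have real part the center of $J$ and imaginary part $|J|$, and let $G(\lambda)=|\lambda-z|^{-2}$. We get
\begin{equation}\label{flow}
\int_0^1\nu[u-s\e p](p\otimes G)\,ds=\sum_n\int_{\lambda_n^0}^{\lambda_n^1}G\,d\lambda\leq\frac\pi{|J|}.
\end{equation}
On the other hand $\nu[v](p\otimes G)=\e\|R_v(z)T_p^{1/2}\|_{\Sc_2}^2$ for every $v$, and
$$R_u(z)=\big(1+s\e R_u(z)T_p\big)R_{u-s\e p}(z).$$
The first factor has norm at most $1+C\e/(|I||J|)\leq C$. Hence \eqref{flow} implies $\nu[u](p\otimes G)\leq C/|J|$. We conclude because $p\otimes G\geq c|I|^{-1}|J|^{-2}$ on $I\times J$.\fin

\noindent{\bf Proof of Proposition \ref{aver}.}
Let $\tau=\min\big(T,K^{-1}(\e K)^{-2/3}\big)$. We can cover $[t_0,t_0+T]$ by at most $2T/\tau$ intervals of length $\tau$. By the group property it is enough to bound the average over $[0,\tau]$. We may assume that $g$ is real, and we write $\nu=\nu[u_0]$.

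Apply Proposition \ref{transport} to $\Delta_K\chi$, for an arbitrary $\chi\in L^\infty$. By duality,
$$\|\Delta_K\rho_g[u(s)]-m_s\|_{L^1}\leq C(\e K)^{1/3}|g|_*,\qquad0\leq s\leq\tau,$$
where
$$\widehat m_s(k)=\varphi_0(k/K)\int e^{-ik(x-2\lambda s)}g(\lambda)\,d\nu(x,\lambda).$$
Fix an even Schwartz function $\theta\geq\one_{[-1,1]}$ with $\widehat\theta$ supported in $[-1,1]$. Then
$$\frac1\tau\int_\R\theta(s/\tau)\|m_s\|^2ds=\iint g(\lambda)g(\lambda')\,{\mathcal K}(x-x',\lambda-\lambda')\,d\nu(x,\lambda)\,d\nu(x',\lambda'),$$
with
$${\mathcal K}(x,\xi)=\sum_k\varphi_0(k/K)^2\,\widehat\theta(2k\tau\xi)\,e^{-ikx}.$$
This kernel vanishes for $|\xi|>(K\tau)^{-1}$. For the other values of $\xi$, its coefficients are smooth functions of $k/K$ with uniform bounds. Hence $|{\mathcal K}(x,\xi)|\leq CK(1+K|x|)^{-2}$ for $|x|\leq\pi$.

Since $\e K^2\tau\leq1$, Lemma \ref{excl} applies to rectangles with sides $K^{-1}$ and $2(K\tau)^{-1}$. Summing over such rectangles we find, for all $(x,\lambda)$,
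$$\int|{\mathcal K}(x-x',\lambda-\lambda')|\,d\nu(x',\lambda')\leq C(K\tau)^{-1}.$$
Together with \eqref{count} and $\|g\|_{L^\infty}\leq|g|_*$, this gives
$$\frac1\tau\int_0^\tau\|m_s\|^2ds\leq C(K\tau)^{-1}|g|_*^2 .$$
Finally $(K\tau)^{-1/2}\leq(KT)^{-1/2}+(\e K)^{1/3}$.\fin

\section{The density of states of a stationary law}\label{secDos}

The operator $L_u$ is nonlocal. We show here that its local density of states nevertheless depends only on the local profile. For $V\in L^2_{loc}(\R)$, let $V^\e$ be the $2\pi$-periodic function equal to $V(x/\e)$ on $[0,2\pi)$.

\begin{prop}\label{dos}
For every stationary law $P$ there is a function $f_P:\R\to[0,1]$ such that
$$\lim_{\e\to0}\E_P\,\nu[V^\e](1\otimes g)=\int gf_P\,d\lambda,\qquad g\in C_c^\infty(\R).$$
It satisfies
\begin{equation}\label{fatou}
e(P):=2\int\lambda(\one_{\lambda>0}-f_P)\,d\lambda\leq m(P).
\end{equation}
If $(u^\e)$ has the local profile $(P_x)$, then
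$$\nu[u^\e](b)\to\iint b(x,\lambda)f_{P_x}(\lambda)\,dx\,d\lambda,\qquad b\in C_c(\T\times\R).$$
\end{prop}

The first lemma reduces the problem to bounded potentials, and the second treats that case. We use the fact that the diagonal of a trace class operator $B$ has $L^1$ norm at most $\|B\|_{\Sc_1}$. Note that $\rho_g[u]$ is the diagonal of $\e g(L_u)$.

\begin{lem}\label{stab}
For $g\in C_c^\infty(\R)$, $u,v\in L^2(\T)$ and $\kappa\geq1$,
$$\e\|g(L_u)-g(L_v)\|_{\Sc_1}\leq C_g\big(\kappa^{-1}\|u\|^2+\kappa^{1/2}\|u-v\|\big).$$
\end{lem}

\pf Let $B=T_uR_0(i\kappa)$, so that $R_u(i\kappa)=R_0(i\kappa)(1-B)^{-1}$. By \eqref{HS}, we have $\|Bh\|\leq\|h\|/2$ on a subspace $E$ of codimension $d\leq C\|u\|^2/(\e\kappa)$. Thus $(1-B)^{-1}$ is bounded by $2$ on $(1-B)E$.

Let $z$ be a nonreal point of the support of $\tilde g$. The operator $X=(L_u-i\kappa)R_u(z)$ is invertible, and $\|X\|\leq C_g\kappa/|\im z|$. Let $Q$ be the orthogonal projector on $X^{-1}(1-B)E$, which has codimension $d$. Then
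$$(R_v(z)-R_u(z))Q=R_v(z)\cdot T_{v-u}R_0(i\kappa)\cdot(1-B)^{-1}XQ .$$
By \eqref{HS}, the trace norm of this operator is at most
$$C_g\,\e^{-1}\omega(z)^{1/2}|\im z|^{-1}\kappa^{1/2}\|u-v\|.$$
The operator $(R_v(z)-R_u(z))(1-Q)$ has rank at most $d$ and norm at most $2|\im z|^{-1}$. We conclude by \eqref{hs}.\fin

\begin{lem}\label{local}
Let $g\in C_c^\infty(\R)$ and $M,\delta>0$. There is a bounded continuous function $F$ on $L^2_{loc}(\R)$ with the following properties. It depends only on the restriction of $\Theta_MV$ to a bounded interval. For all sufficiently small $\e$ and all $v$ with $\|v\|_{L^\infty}\leq M$,
$$\int_\T\big|\rho_g[v](x)-F(v(x+\e\,\cdot))\big|dx\leq\delta .$$
\end{lem}

\pf Let $z_\pm=\pm2iM$. By the Stone-Weierstrass theorem, $|\lambda-z_+|^2g(\lambda)$ is a uniform limit on $\R$ of polynomials in $(\lambda-z_+)^{-1}$ and $(\lambda-z_-)^{-1}$. By \eqref{HS}, we can therefore approximate $g(L_v)$, in the norm $\e\|\cdot\|_{\Sc_1}$, by linear combinations of products of at least two resolvents $R_v(z_\pm)$.

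The series $R_v(z_\pm)=\sum_nR_0(z_\pm)(T_vR_0(z_\pm))^n$ converges geometrically, both in operator norm and in the norm $\e^{1/2}\|\cdot\|_{\Sc_2}$, uniformly in $\e$ and $v$. Hence, up to an error $\delta/2$ in the norm $\e\|\cdot\|_{\Sc_1}$, the operator $g(L_v)$ is a fixed finite linear combination of the operators
\begin{equation}\label{word}
r_0(\e D)\,v_1\,r_1(\e D)\cdots v_n\,r_n(\e D),\qquad n\geq1,
\end{equation}
acting on $L^2(\T)$. Here $v_i\in\{1,v\}$ and $r_i(\xi)=\one_{\xi\geq0}(\xi-z_\pm)^{-1}$.

Choose $k_i\in C_c^\infty(\R)$ such that $\sup|\widehat k_i|\leq2\sup|r_i|$ and $\|r_i-\widehat k_i\|_{L^2(\R)}$ is small. The quantity $\e\|(r_i-\widehat k_i)(\e D)\|_{\Sc_2}^2$ is a Riemann sum for $\|r_i-\widehat k_i\|^2_{L^2(\R)}$. Since \eqref{word} contains at least two multipliers, we may replace every $r_i$ by $\widehat k_i$, at a total cost $\delta/2$ when $\e$ is small.

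For small $\e$, the diagonal at $x$ of $\e$ times the resulting product is
$$2\pi\int_{\R^n}k_0(-y_1)V_1(y_1)k_1(y_1-y_2)\cdots V_n(y_n)k_n(y_n)\,dy,$$
where $V_i=v_i(x+\e\,\cdot)$. We define $F(V)$ as the linear combination of these integrals, with $v(x+\e\,\cdot)$ replaced by $\Theta_MV$.\fin

The two lemmas show that, for small $\e$, all $u\in L^2(\T)$ and all $\kappa\geq1$,
\begin{equation}\label{approx}
\int_\T\big|\rho_g[u](x)-F(u(x+\e\,\cdot))\big|dx\leq\delta+C_g\big(\kappa^{-1}\|u\|^2+\kappa^{1/2}\|u-\Theta_Mu\|\big).
\end{equation}

\noindent{\bf Proof of Proposition \ref{dos}.}
Put $s_M(P)=\E_P\int_0^1\big(V^2-(\Theta_MV)^2\big)dy$. This quantity is at most $m(P)$ and tends to $0$ as $M\to\infty$. Note also that $(V-\Theta_MV)^2\leq V^2-(\Theta_MV)^2$.

Take the expectation of \eqref{approx} with $u=V^\e$. By stationarity and the locality of $F$,
\begin{equation}\label{cauchy}
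\limsup_{\e\to0}\big|\E_P\,\nu[V^\e](1\otimes g)-\E_PF\big|\leq\delta+C_g\big(\kappa^{-1}m(P)+\kappa^{1/2}s_M(P)^{1/2}\big).
\end{equation}
The right-hand side can be made arbitrarily small, so the limit in the statement exists. By \eqref{count} it is also the limit of $\int g\,\E_P{\mathcal N}_{V^\e}\,d\lambda$. Hence it is given by a density $f_P$ with values in $[0,1]$. The limit is a measurable function of $P$, so we can choose $f_P(\lambda)$ jointly measurable. Inequality \eqref{fatou} follows from \eqref{trace}, since the integrand there is nonnegative and $\E_P\|V^\e\|^2=m(P)$.

Now let $(u^\e)$ have the local profile $(P_x)$. Applying \eqref{profile} to the functional $\int_0^1(\Theta_MV)^2dy$, we get
\begin{equation}\label{trunc}
\limsup_{\e\to0}\|u^\e-\Theta_Mu^\e\|^2\leq\int s_M(P_x)dx,
\end{equation}
and the right-hand side tends to $0$ as $M\to\infty$. By \eqref{approx}, \eqref{profile} and \eqref{cauchy}, for $\chi\in C(\T)$ with $|\chi|\leq1$,
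\begin{multline*}
\limsup_{\e\to0}\Big|\nu[u^\e](\chi\otimes g)-\iint\chi gf_{P_x}\,dx\,d\lambda\Big|\\
\leq2\delta+2C_g\Big(\kappa^{-1}\int m(P_x)dx+\kappa^{1/2}\Big(\int s_M(P_x)dx\Big)^{1/2}\Big).
\end{multline*}
Let $M\to\infty$, then $\kappa\to\infty$ and $\delta\to0$. The case of a general $b$ follows by density and \eqref{count}.\fin

\section{Proof of Theorem \ref{main}}\label{secMain}

We need two more lemmas, to pass from $\nu[u]$ to $u$ and to $u^2$. Set $\varphi_\kappa(\lambda)=\varphi(\lambda/\kappa)$. The function $\rho_{\varphi_\kappa}[0]$ is the constant $\e\sum_{n\geq0}\varphi_\kappa(\e n)$.

\begin{lem}\label{field}
For $u\in L^2(\T)$, $\kappa\geq2$ and dyadic $K\leq1/\e$,
$$\big\|\pi_Ku-\pi_K\rho_{\varphi_\kappa}[u]+\rho_{\varphi_\kappa}[0]\big\|_{L^1}\leq C\kappa^{-1}(1+\|u\|^2).$$
\end{lem}

\pf By duality it is enough to test $u-\rho_{\varphi_\kappa}[u]+\rho_{\varphi_\kappa}[0]$ against trigonometric polynomials $\chi$ of degree at most $2/\e$ with $|\chi|\leq1$. We insert
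$$R_u-R_0=R_0T_uR_0+R_0T_uR_uT_uR_0$$
in \eqref{hs}, with the extension $\tilde\varphi(z/\kappa)$, and pair with $\e T_\chi$. By \eqref{HS}, the second term contributes at most
$$C\|u\|^2\int_\C\kappa^{-1}|(\bar\partial\tilde\varphi)(z/\kappa)|\,\frac{\omega(z)}{|\im z|}\,d^2z\leq C\kappa^{-1}\|u\|^2 .$$
The first term, computed in the Fourier basis, contributes $\sum_k\alpha_k\,\widehat\chi(-k)\widehat u(k)$, where for $k\neq0$
$$\alpha_k=-\frac1{|k|}\sum_{j\geq0}\big(\varphi_\kappa(\e j+\e|k|)-\varphi_\kappa(\e j)\big)=\frac1{|k|}\sum_{0\leq j<|k|}\varphi_\kappa(\e j).$$
Since $\e|k|\leq2\leq\kappa$, we have $\alpha_k=1$. Finally $\alpha_0=-\e\sum_{j\geq0}\varphi_\kappa'(\e j)=1+O(\e/\kappa)$.\fin

\begin{lem}\label{equi}
Under the assumptions of Theorem \ref{main}, let $k\geq1$ and $w^\e(t)=\int e^{-ikx}u^\e(t)^2dx$. Then
$$\lim_{h\to0}\ \limsup_{\e\to0}\ \sup_{|t-s|\leq h}|w^\e(t)-w^\e(s)|=0 .$$
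\end{lem}

\pf We drop the superscript $\e$ and write $L=L_{u_0}$, $\psi=\Pi u_0$. By Lemma \ref{W},
$$w(t)=2\langle A_t^k\psi|\psi\rangle+\sum_{0<j<k}\widehat u(t,j)\,\widehat u(t,k-j).$$
By \eqref{bo} and the conservation of the $L^2$ norm, the last sum is Lipschitz in $t$, uniformly in $\e$.

By \eqref{comm}, $\|LS^*\phi\|\leq\|L\phi\|+(1+\|u_0\|)\|\phi\|$. Hence $A_t$ is bounded for the graph norm of $L$, uniformly in $t$ and $\e$. A telescoping sum then gives
$$\|(A_t^k-A_s^k)\phi\|\leq C_k|t-s|\big(\|\phi\|+\|L\phi\|\big),\qquad\phi\in H^1_+ .$$
Since $A_t$ is a contraction, it suffices to find, for each $\delta>0$, functions $\phi\in H^1_+$ such that $\limsup_\e\|\psi-\phi\|\leq\delta$ and $\sup_\e\|L\phi\|<\infty$.

Let $v(x)=\eta^{-1}\int_0^\eta\Theta_Mu_0(x+\e y)dy$. By \eqref{trunc} and \eqref{profile}, we have $\limsup_\e\|u_0-v\|\leq\delta/2$ if we choose first $M$ large and then $\eta$ small. The functions $v$ and $\e Dv$ are bounded, uniformly in $\e$. Put
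$$q=\Pi v,\qquad r=2\Pi(|q|^2)-\|q\|^2,\qquad\phi=\frac q{1+\gamma r},\quad\gamma>0 .$$
By the theorem of M. Riesz, $q$, $r$, $\e Dq$ and $\e Dr$ are uniformly bounded in every $L^p$ with $p<\infty$. Moreover $r\in H^1_+$ and $\operatorname{Re}r=|q|^2$. Therefore $\phi\in H^1_+$, and
$$|\phi|\leq\gamma^{-1/2},\qquad\|\phi-q\|\leq\gamma\|rq\|,\qquad\|\e D\phi\|\leq\|\e Dq\|+\gamma\|q\,\e Dr\| .$$
We fix $\gamma$ so that $\|\phi-q\|\leq\delta/2$, and we observe that $\|L\phi\|\leq\|\e D\phi\|+\gamma^{-1/2}\|u_0\|$.\fin

\noindent{\bf Proof of Theorem \ref{main}.}
By \eqref{fatou} and $0\leq f\leq1$, the integral
\begin{equation}\label{integ}
\iint(1+|\lambda|)\,\big|f(t,x,\lambda)-\one_{\lambda>0}\big|\,dx\,d\lambda
\end{equation}
is finite at $t=0$. It does not depend on $t$, so $\bar u(t)$ and $\bar e(t)$ belong to $L^1(\T)$.

\medskip\noindent{\em First step: the limit of $\nu$.}
For smooth $b$, estimate \eqref{egorov} and Proposition \ref{dos} give
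$$\nu[u^\e(t)](b)=\nu[u_0^\e](b^t)+O(\e)\to\iint b^tf(0)\,dx\,d\lambda=\iint bf(t)\,dx\,d\lambda .$$
The convergence is uniform in $|t|\leq T$. Indeed, the functions $b^t$ have a common compact support and form a compact set for the uniform norm. We pass to continuous $b$ by \eqref{count}.

\medskip\noindent{\em Second step: the limit of $u$.}
Let $\chi$ be a trigonometric polynomial. By Lemma \ref{field} and the first step, uniformly in $|t|\leq T$,
$$\int\chi u^\e(t)dx=\iint\chi\,\varphi_\kappa\,\big(f(t)-\one_{\lambda>0}\big)dx\,d\lambda+O(\kappa^{-1})+o(1)$$
as $\e\to0$. We let $\kappa\to\infty$ using \eqref{integ}. The $L^2$ bound allows us to pass to continuous $\chi$.

\medskip\noindent{\em Third step: the nonzero modes of $u^2$.}
By \eqref{integ}, the Fourier coefficients of $\bar e$ are continuous in $t$, and $\partial_t\bar u+\partial_x\bar e=0$. For $k\geq1$, equation \eqref{bo} and the second step give
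$$ik\int_0^tw^\e(s)ds=\widehat{u^\e}(0,k)-\widehat{u^\e}(t,k)+O(\e)\to ik\int_0^t\widehat{\bar e}(s,k)ds .$$
By Lemma \ref{equi}, it follows that $w^\e(t)\to\widehat{\bar e}(t,k)$, uniformly in $|t|\leq T$.

\medskip\noindent{\em Fourth step: the zero mode of $u^2$.}
We claim that $e(P)=m(P)$ for every stationary law $P$. Assume first that $P$ is ergodic. Apply the third step, with $t=0$ and $k=1$, to a typical sample of \eqref{data} with $a=0$ and $\sigma=\one_{[0,\pi)}$. The density of states of the zero field is $\one_{\lambda>0}$, so $\bar e(0)=e(P)\sigma$. By the ergodic theorem, $(u_0^\e)^2$ converges weakly to $m(P)\sigma$. Since $\widehat\sigma(1)\neq0$, the claim follows in this case.

For a general $P$, dominated convergence in the definition of $f_P$ shows that $f_P$ is the average of the densities of states of the ergodic components. The claim follows by Tonelli's theorem.

Returning to the given data, we obtain
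$$\|u^\e(t)\|^2=\|u_0^\e\|^2\to\int m(P_x)dx=\int\bar e(0)dx=\int\bar e(t)dx .$$
All Fourier coefficients of $u^\e(t)^2$ thus converge uniformly, and its mass is bounded. This completes the proof of (i).

\medskip\noindent{\em Fifth step: strong convergence.}
Write $\rho^\e=\rho_g[u^\e]$ and $\bar\rho=\int gf\,d\lambda$, and fix a dyadic $K_0$. Summing Proposition \ref{aver} over the dyadic $K$ in $(K_0,K_\e]$, we get
$$\|\pi_{K_\e}\rho^\e-\pi_{K_0}\rho^\e\|_{L^1([-T,T]\times\T)}\leq C_{g,T}\big(K_0^{-1/2}+(\e K_\e)^{1/3}\big).$$
By (i), $\pi_{K_0}\rho^\e\to\pi_{K_0}\bar\rho$ uniformly. Letting $K_0\to\infty$, we find that $\pi_{K_\e}\rho^\e\to\bar\rho$ in $L^1$. Now take $g=\varphi_\kappa$. Lemma \ref{field} and \eqref{integ} give
$$\limsup_{\e\to0}\|\pi_{K_\e}u^\e-\bar u\|_{L^1([-T,T]\times\T)}\leq C\kappa^{-1},$$
and $\kappa$ is arbitrary.\fin

\section{Proof of Theorem \ref{clt}}

By \eqref{egorov}, $|Y_t^\e(b)-Y_0^\e(b^t)|\leq C\e^{1/2}$ for every realization. The map $b\mapsto Y_0^\e(b)$ is linear. It is therefore enough to prove the following for a fixed finite sum $b=\sum_i\chi_i\otimes g_i\in{\mathcal A}$: the variance of $Z_\e=Y_0^\e(b)$ has a limit $\Sigma$, and $Z_\e$ converges in law to a centered gaussian variable of variance $\Sigma$. We use the gaussian integration by parts method of Nourdin and Peccati \cite{NP}. We write $u=u_0^\e$ and $R=R_u(z)$.

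\medskip\noindent{\em First step: a bound on the gradient.}
The map $u\mapsto\nu[u](b)$ is bounded and $C^1$ on $L^2(\T)$. The derivative of $R$ in the direction $h$ is $RT_hR$, so the gradient is
$$G[u](x)=\sum_i\frac\e\pi\int_\C\bar\partial\tilde g_i(z)\,(RT_{\chi_i}R)(x,x)\,d^2z .$$
Since $R$ is normal, $|(RT_\chi R)(x,x)|\leq\|\chi\|_{L^\infty}N^2$, where $N$ is the norm of the linear form $h\mapsto(Rh)(x)$. Let $e_x\in L^2_+$ represent the form $h\mapsto(R_0(z)h)(x)$. Then $\e\|e_x\|^2\leq C\omega(z)$. From $R=R_0+R_0T_uR$ we get
$$N\leq\|e_x\|+|\im z|^{-1}\|ue_x\| .$$
The moments of $u(x)$ are bounded uniformly in $x$ and $\e$. By Minkowski's inequality,
\begin{equation}\label{L4}
\sup_{\e,x}\E\,|G[u](x)|^4<\infty .
\end{equation}

\medskip\noindent{\em Second step: locality of the gradient.}
Let $h\in L^\infty$ and let $\chi$ be a trigonometric polynomial. By Lemma \ref{commut}, $\|[R,T_\chi]\|_{\Sc_1}\leq C_\chi|\im z|^{-1}$. The operator $T_hT_\chi-T_{h\chi}$ has rank at most the degree of $\chi$. Therefore
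$$\big|\tr(RT_\chi RT_h)-\tr(R^2T_{h\chi})\big|\leq C_\chi|\im z|^{-2}\|h\|_{L^\infty}.$$
Since $\pi^{-1}\int\bar\partial\tilde g\,R^2d^2z=-g'(L_u)$, this implies
$$\Big\|G[u]+\sum_i\chi_i\,\rho_{g_i'}[u]\Big\|_{L^1}\leq C\e .$$
Together with \eqref{approx}, this shows that, as $\e\to0$, we can approximate $G[u]$ arbitrarily well in $L^1(\Omega\times\T)$ by functions
\begin{equation}\label{Gloc}
{\mathcal F}\big(x,u(x+\e\,\cdot)\big).
\end{equation}
Here $\Omega$ is the probability space, and $\mathcal F$ is real, bounded, continuous, independent of $\e$, and local in its second argument.

The approximation also holds in $L^2(\Omega\times\T)$, after truncating $\mathcal F$. This follows from \eqref{L4} and the inequality
$$\|G-\Theta_M{\mathcal F}\|_{L^2}\leq\|G-\Theta_MG\|_{L^2}+\big(2M\|G-{\mathcal F}\|_{L^1}\big)^{1/2}.$$

\medskip\noindent{\em Third step: conclusion.}
Let $c$ be the covariance of $V$ and let $V'$ be an independent copy of $V$. Let $u_s$ be given by \eqref{data} with $V$ replaced by $sV+\sqrt{1-s^2}\,V'$. The gaussian covariance identity gives, for every $C^1$ function $\phi$ with bounded derivative,
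$$\E[Z_\e\phi(Z_\e)]=\E[\phi'(Z_\e)\Gamma_\e],$$
where
$$\Gamma_\e=\frac1\e\int_0^1\iint_{[0,2\pi)^2}\sigma(x)\sigma(x')\,c\Big(\frac{x-x'}\e\Big)G[u](x)\,G[u_s](x')\,dx\,dx'\,ds .$$
Since $c\in L^1(\R)$, the bilinear form in this formula is bounded on $L^2(\T)\times L^2(\T)$, uniformly in $\e$. Moreover $u_s$ has the same law as $u$. By \eqref{L4} and the second step, we can replace $G$ by \eqref{Gloc}, with an arbitrarily small error in $L^1(\Omega)$.

After this replacement and the change of variables $x=\e y$, the quantity $\Gamma_\e$ becomes a slowly weighted average, over $0\leq y\leq2\pi/\e$, of a bounded functional of the translates of $(V,V')$. This pair is ergodic, because its spectral measure is absolutely continuous. By the ergodic theorem the average converges in $L^1(\Omega)$ to a constant. Hence $\Gamma_\e$ itself converges in $L^1(\Omega)$ to a constant $\Sigma$.

Taking $\phi(x)=x$ gives $\E Z_\e^2\to\Sigma$. Taking $\phi(x)=e^{i\xi x}$ gives
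$$\frac d{d\xi}\E e^{i\xi Z_\e}=-\xi\Sigma\,\E e^{i\xi Z_\e}+o(1),$$
locally uniformly in $\xi$. Therefore $\E e^{i\xi Z_\e}\to e^{-\Sigma\xi^2/2}$.\fin

\section{Proof of Theorems \ref{hom} and \ref{gibbs}}\label{secLast}

\noindent{\bf Proof of Theorem \ref{hom}.}
Put $d=T^{-1/2}+(\e K)^{1/3}$, so that $d\leq2$. For $\kappa\geq2$, Lemma~\ref{field}, applied with $K$ and with $1/2$, gives
$$\|(\pi_K-\pi_{1/2})u(t)\|_{L^1}\leq\|(\pi_K-\pi_{1/2})\rho_{\varphi_\kappa}[u(t)]\|_{L^1}+C\kappa^{-1}(1+\|u_0\|^2).$$
We have $\pi_{1/2}u(t)=\int u_0\,dx$ and $|\varphi_\kappa|_*\leq C\kappa$. Summing Proposition \ref{aver} over the dyadic frequencies between $1$ and $K$, we bound the time average of the first term on the right by $C\kappa d$. It remains to choose $\kappa=4(1+\|u_0\|)d^{-1/2}$.\fin

\noindent{\bf Proof of Theorem \ref{gibbs}.}
Let $Q_\beta(u)=\e^{-1}\nu[u](\beta)$, which is a bounded continuous function on $L^2(\T)$. Since $\mu$ is invariant,
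$$d\big((\Phi_t)_*\mu^\beta\big)=Z_\beta^{-1}e^{-Q_\beta\circ\Phi_{-t}}d\mu .$$
We have $\beta^{-t}=\beta_t$. Hence \eqref{egorov} gives
$$|Q_\beta(\Phi_{-t}u)-Q_{\beta_t}(u)|\leq C_\beta(1+|t|)\qquad\text{for every }u\in L^2(\T).$$
Taking exponentials and integrating with respect to $\mu$, we get the same bound for $|\log(Z_\beta/Z_{\beta_t})|$. The theorem follows with $C=2C_\beta$.\fin

\end{document}
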